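\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\sE}{\mathsf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\nw}{\|w\|_*}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}
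\DeclareMathOperator{\sech}{sech}

\title{On the collision problem for slow dark solitons\\
of non-integrable Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the collision of $N\ge2$ dark solitons with speeds of order $v\ll1$ for the
one-dimensional Schr\"odinger equation with a general defocusing nonlinearity, under the usual
stability condition for the black soliton. The solitons survive the collision, and their speeds
follow a solution of the Toda lattice for all times. The collision emits sound with energy
$C\beta^2v^5\ln^2(1/v)+O(v^5\ln(1/v))$, where $C>0$ and $\beta$ are explicit. The number $\beta$
vanishes for the integrable cubic equation, but not for any cubic--quintic equation or any
higher odd power. In these cases slow collisions are inelastic, and two solitons that meet
head-on leave faster than they arrived. The proof uses an approximate solution containing the
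outgoing sound wave, a modulated energy estimate, and the monotonicity of localized momenta.
\end{abstract}

\section{Introduction}

\subsection{Background}
Given a smooth function $f:[0,\infty)\to\R$, the nonlinear Schr\"odinger equation on a nonzero
background is
\begin{equation}\label{nls}
i\partial_t\Psi+\partial_x^2\Psi+f(|\Psi|^2)\Psi=0,\qquad (t,x)\in\R\times\R,\qquad
\lim_{|x|\to\infty}|\Psi|=1 .
\end{equation}
We set $F(\rho)=\int_\rho^1f$ and assume
\begin{equation}\label{H1}\tag{H1}
f(1)=0,\qquad f'(1)<0,\qquad F>0\ \text{on }[0,1).
\end{equation}
The speed of sound is $\kappa=\sqrt{-2f'(1)}$. The flow preserves the energy
\[
E(\Psi)=\int_\R e(\Psi)\,dx,\qquad e(\Psi)=|\Psi_x|^2+F(|\Psi|^2),
\]
on the space $\mathcal X=\{\Psi\in H^1_{loc}:\Psi_x\in L^2,\ 1-|\Psi|^2\in L^2\}$.

The \emph{black soliton} is the odd increasing stationary solution $U$, given by
$U'=\sqrt{F(U^2)}$. We denote
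\[
A=\lim_{y\to+\infty}e^{\kappa y}(1-U(y))>0,\qquad m=\int_\R(1-U^2)\,dy .
\]
It belongs to a smooth family of \emph{dark solitons} $U_c(x-ct)$, $|c|\le c_0$, which we
normalize by $U_c(-\infty)=-1$ and $U_c(+\infty)=e^{i\delta(c)}$, $\delta(0)=0$
(Lemma~\ref{tw}). Their energy and momentum,
\[
\sE(c)=E(U_c),\qquad \sP(c)=\int_\R\Im(\overline{U_c}U_c')\,dy-\delta(c),
\]
satisfy $\sE'=c\,\sP'$. Our second assumption is
\begin{equation}\label{H2}\tag{H2}
M:=-\sP'(0)>0 .
\end{equation}
Thus $\sE(c)=\sE(0)-Mc^2/2+O(c^4)$, and a slow dark soliton accelerates when it loses energy.

Condition \eqref{H2} is the stability criterion of Barashenkov \cite{Ba}. Chiron \cite{Ch}
proved that $U$ is orbitally stable if $M>0$ and unstable if $M<0$. See also
\cite{BGSS,GS} for the cubic equation $f=1-\rho$, \cite{AC} for the quintic equation
$f=1-\rho^2$, and \cite{LQ} for quasilinear models. Chains of dark solitons with nonzero speeds
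that move away from each other are stable for the cubic equation, by B\'ethuel, Gravejat and
Smets \cite{BGS}. Berthoumieu \cite{Be} treated general nonlinearities for speeds close to
$\kappa$. These results concern solitons that do not collide.

The cubic equation is integrable, and its solitons collide elastically \cite{ZS}. Formal
computations predict that slow dark solitons repel each other with an exponential force
\cite{KK,Th}, which leads to the Toda lattice \cite{MNC}. They also predict that a dark soliton
whose speed changes emits sound \cite{PKA}. Holmer and Malik \cite{HM} recently proved such an
emission for a single gray soliton of the cubic equation driven by an external field.
Simulations of a model of superfluid Fermi gases show dark solitons that are faster after a
collision than before \cite{VA}. We know of no rigorous description of a collision of dark
solitons for a non-integrable equation of the form \eqref{nls}.

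For other non-integrable models, Martel and Merle \cite{MM11} described the collision of two
nearly equal solitons of the quartic gKdV equation and proved that it is inelastic. Moutinho
proved that the defect is $O(v^k)$ for every $k$ when two kinks of the $\phi^6$ model \cite{Mo1},
or two bright Schr\"odinger solitons of equal mass and opposite phase \cite{Mo2}, collide with
small speed $v$. In these two problems the linear waves have a spectral gap.

Equation \eqref{nls} has no such gap, because sound waves have arbitrarily low frequencies. We
show that its slow collisions radiate at a finite order in $v$, and we compute the leading term.

\subsection{Main results}
For $X_1<\dots<X_N$ and small $c_1,\dots,c_N$, we define the chain
\[
S(X,c)(x)=\prod_{j=1}^NU_{c_j}(x-X_j).
\]
The energy does not control the phase over long distances. As in \cite{KL}, we therefore use a
distance in which the phase is adjusted locally:
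\[
\dist(\Psi,\Phi)^2=\sum_{k\in\mathbb Z}\ \inf_{\gamma\in\R}
\|\Psi-e^{i\gamma}\Phi\|^2_{H^1(k-1,k+1)} .
\]

Let $N\ge2$ and $\lambda=4\kappa^2/M$. We fix an arbitrary solution $q(\tau)$ of the Toda lattice
\begin{equation}\label{toda}
q_j''=\lambda A^2\big(e^{-\kappa(q_j-q_{j-1})}-e^{-\kappa(q_{j+1}-q_j)}\big),\qquad 1\le j\le N,
\end{equation}
where $q_0=-\infty$ and $q_{N+1}=+\infty$. By Moser's theorem \cite{Mos}, the limits
$s_j^\pm=q_j'(\pm\infty)$ exist, $s_1^+<\dots<s_N^+$, and $s_j^-=s^+_{N+1-j}$. Hence
\[
\Upsilon(\tau)=A^2\sum_{j=1}^{N-1}e^{-\kappa(q_{j+1}(\tau)-q_j(\tau))}
\]
decays exponentially, and $q_j-s_j^\pm\tau$ converges exponentially to a limit $b_j^\pm$ as
$\tau\to\pm\infty$. For $0<v\ll1$ we set $\ell=\ln(1/v)$ and
\[
X^0_j(t)=q_j(vt)+\frac{2j\ell}\kappa,\qquad c^0=\dot X^0,\qquad c^\pm=vs^\pm,\qquad
X_j^-(t)=c_j^-t+b_j^-+\frac{2j\ell}\kappa .
\]
Finally, we define
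\begin{equation}\label{beta}
\beta=1-\frac mM-\frac{f''(1)}{f'(1)},\qquad
\cE_v=\frac{16\beta^2}{\kappa^2}\Big(\int_\R\Upsilon'(\tau)^2d\tau\Big)v^5\ell^2 .
\end{equation}
The integral is positive, because $\Upsilon$ is positive and tends to zero.

\begin{theorem}\label{main}
Assume \eqref{H1} and \eqref{H2}. There exist $K,C>0$ and, for each $\varepsilon>0$, a number
$v_0>0$ with the following property. If $0<v<v_0$ and $T=K\ell/v$, then \eqref{nls} has a global
solution $\Psi$ in $\mathcal X$ such that:
\begin{enumerate}
\item[(i)] For $t\le-T$, we have $\dist\big(\Psi(t),S(X^-(t),c^-)\big)\le e^{-v|t|/C}$.
\item[(ii)] For every $t\in\R$ there are $X(t),c(t)\in\R^N$ satisfying
\begin{gather*}
\dist\big(\Psi(t),S(X(t),c(t))\big)\le v^{2-\varepsilon},\qquad
|c(t)-c^0(t)|\le v^{3-\varepsilon},\\
|X(t)-X^0(t)|\le v^{2-\varepsilon}+Cv^{5/2}(t-T)_+ .
\end{gather*}
\item[(iii)] For every $t\ge T$ and every $j$,
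\[
\Big|\int_{|x|\ge\kappa t/4}e(\Psi(t))\,dx-\cE_v\Big|\le Cv^5\ell,\qquad
\Big|\int_{|x-X_j(t)|\le10\ell/\kappa}e(\Psi(t))\,dx-\sE(c_j(t))\Big|\le Cv^5 .
\]
\item[(iv)] For every $t\ge T$, we have
$\big|\sum_j\sE(c_j^-)-\sum_j\sE(c_j(t))-\cE_v\big|\le Cv^5\ell$.
\end{enumerate}
\end{theorem}

If $\beta\ne0$, this solution is a pure $N$-soliton as $t\to-\infty$ but not as $t\to+\infty$.
No symmetry is assumed, and the description is stable.

\begin{theorem}\label{stable}
In the setting of Theorem~\ref{main}, let $\Psi$ be any solution of \eqref{nls} in $\mathcal X$
such that
\begin{equation}\label{data}
\dist\big(\Psi(-T),S(X^-(-T),c^-)\big)\le v^3 .
\end{equation}
Then $\Psi$ exists for all $t\ge-T$, satisfies (ii) for $t\ge-T$, and satisfies (iii).
\end{theorem}

\begin{corollary}\label{two}
Let $N=2$ and $c^-=(v,-v)$. Then $\cE_v=\frac{16\beta^2M^2}{15\kappa^2}v^5\ell^2$, and the
solution of Theorem~\ref{main} satisfies, uniformly for $t\ge T$,
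\[
(-1)^jc_j(t)=v+\frac{8\beta^2M}{15\kappa^2}\,v^4\ln^2\frac1v+O\Big(v^4\ln\frac1v\Big),
\qquad j=1,2 .
\]
\end{corollary}

The hypotheses can be checked for the standard models.

\begin{proposition}\label{examples}
For $f=1-\rho$ we have $\beta=0$. If $f$ is a polynomial of degree two satisfying \eqref{H1}, or
if $f=1-\rho^k$ with an integer $k\ge2$, then \eqref{H2} holds and $\beta\neq0$.
\end{proposition}

\begin{remark}
The size of $\cE_v$ has a simple explanation. During the collision, the density between two
neighboring solitons has a plateau of height proportional to $\beta v^2$ and of length
$2\ell/\kappa$. This mass is exchanged with the background in a time of order $1/v$. The exchange
produces a sound wave of amplitude $\beta v^3\ell$ and length $1/v$.
\end{remark}

\begin{remark}
We do not prove that the incoming solution is unique, or that $c(t)$ converges as $t\to+\infty$.
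When $\beta=0$, we obtain the description of the collision but only an upper bound on the
radiated energy.
\end{remark}

\subsection{Notation}
Constants may depend on $f$, $q$ and $K$, but not on $v$ or $t$. We write $a\prec b$, or
$a=O_\prec(b)$, if $|a|\le C_\varepsilon v^{-\varepsilon}b$ for every $\varepsilon>0$. We fix
$\nu\in(0,\kappa]$ such that
\[
8\nu\le\min_j(s^+_{j+1}-s^+_j),\qquad \Upsilon(\tau)\lesssim e^{-2\nu|\tau|}.
\]
The constant $K$ is large in terms of $f$ and $q$, so that the quantities of the form
$e^{-avT}$ that appear below are at most $v^{20}$.

We set $\ip uw=\Re\int u\bar w$, $\langle y\rangle=1+|y|$ and $g(z)=f(|z|^2)z$. The real-linear
differential $g'(z)w=f(|z|^2)w+2f'(|z|^2)\Re(\bar zw)z$ is symmetric. We also set
\[
L_+=-\partial_y^2-f(U^2)-2U^2f'(U^2),\qquad L_-=-\partial_y^2-f(U^2).
\]
Since $L_+U'=0$ and $U'>0$, the operator $L_+$ is nonnegative with kernel $\R U'$. We denote by
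$\cY$ the space of real smooth functions all of whose derivatives, including the function itself,
are $O(\langle y\rangle^ne^{-\kappa|y|})$ for some $n$. We fix a smooth nondecreasing function
$\sigma$ with $\sigma=0$ on $(-\infty,-1]$ and $\sigma(y)+\sigma(-y)=1$.

We use three elementary properties of $\dist$.
\begin{itemize}
\item[(D1)] $\big\||\Psi_x|-|\Phi_x|\big\|_{L^2}+\big\||\Psi|-|\Phi|\big\|_{L^2}
\lesssim\dist(\Psi,\Phi)$.
\item[(D2)] If $\Phi$ is a well separated chain and $I$ is an interval with $|I|\ge1$, then
$\inf_\gamma\|\Psi-e^{i\gamma}\Phi\|_{H^1(I)}\lesssim|I|\dist(\Psi,\Phi)$. This follows by
comparing the optimal phases on neighboring intervals.
\item[(D3)] By Poincar\'e's inequality, the $k$-th term of $\dist^2$ is at most a constant times
the integral of $|\Psi_x|^2+|\Phi_x|^2+(1-|\Psi|^2)^2+(1-|\Phi|^2)^2$ over $(k-1,k+1)$.
\end{itemize}

The Cauchy theory is standard, see \cite{Ga}. Each $\Psi_0\in\mathcal X$ generates a unique
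maximal solution in $\Psi_0+C_tH^1$, which depends continuously on $\Psi_0$ and continues as long
as it stays bounded. Higher regularity is preserved. In dimension one, all this follows from a
contraction in $H^k$ after subtracting a mollification of $\Psi_0$. We compute with smooth
solutions, and the integrated inequalities extend to $\mathcal X$ by approximation.

\subsection{Organization of the manuscript}
In Section~\ref{pre} we construct an approximate solution with an error of order $v^4$. The Toda
lattice is the solvability condition at order $v^2$. At order $v^3$, the balance of mass forces
us to add an outgoing sound wave. Formal matchings of a single soliton with sound waves go back
at least to \cite{PKA}.

In Section~\ref{energy} we estimate the remainder by an energy with a localized momentum
correction. Such a correction was used for kinks in \cite{JKL,Mo1} to obtain a growth rate
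$o(v)$. Here the energy does not control the $L^2$ norm, so we also use the nonlinear density
variable of \cite{GS} and one phase for each soliton. Section~\ref{coll} concludes the analysis
on $[-T,T]$.

Section~\ref{after} treats $t\ge T$ with the momentum monotonicity of \cite{BGS} and the summation
argument of \cite{MMT}. We add two cutoffs moving with speeds $\pm\kappa/2$, which show that the
sound does not return its energy to the solitons. The main results are proved in
Section~\ref{final}. Appendix~\ref{appA} contains the facts about a single soliton.
Appendix~\ref{appB} constructs the incoming solution by the compactness method of \cite{MM06}.

\section{Preliminaries}\label{pre}

\subsection{Auxiliary estimates}
The next two lemmas are proved in Appendix~\ref{appA}.

\begin{lemma}\label{tw}
There is a smooth family $U_c$, $|c|\le c_0$, of solutions of $-icU_c'+U_c''+g(U_c)=0$, with
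$U_0=U$, $U_{-c}=\overline{U_c}$, $U_c(-\infty)=-1$, $U_c(+\infty)=e^{i\delta(c)}$, and
\[
\big|\partial_c^k\partial_y^l\big(U_c(y)-U_c(\pm\infty)\big)\big|
\lesssim\langle y\rangle^ke^{-\sqrt{\kappa^2-c^2}\,|y|}\qquad\text{for }\pm y\ge0 .
\]
The functions $\delta$ and $\sP$ are smooth and odd, and $\sE'=c\,\sP'$. Moreover,
$\partial_cU_c|_{c=0}=iV$ with $V$ real, the function $V-\delta'(0)\sigma U$ is even and belongs
to $\cY$, and
\[
L_-V=-U',\qquad V(0)\ne0,\qquad 2\ip V{U'}=M,\qquad \delta'(0)=M-\frac m2 .
\]
\end{lemma}

For a complex function $u\in H^1(-R,R)$, we define
\begin{gather*}
\|u\|_{c,R}^2=|u(0)|^2+\int_{-R}^R|u'|^2+(\Re\overline{U_c}u)^2,\qquad
\Lambda_R(u)=\int_{-R}^R\big(U'\Re u,\ U'\Im u,\ UU'\Im u\big),\\
Q_{c,R}(u)=\int_{-R}^R|u'|^2-f(|U_c|^2)|u|^2-2f'(|U_c|^2)(\Re\overline{U_c}u)^2 .
\end{gather*}
Note that $|u(y)|\lesssim\langle y\rangle^{1/2}\|u\|_{c,R}$ and
$|Q_{c,R}(u)|\lesssim\|u\|_{c,R}^2$.

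\begin{lemma}\label{coer}
There is $C>0$ such that $Q_{c,R}(u)\ge C^{-1}\|u\|_{c,R}^2-C|\Lambda_R(u)|^2$ whenever
$|c|\le1/C$ and $R\ge C$.
\end{lemma}

\begin{lemma}\label{ode}
Let $L\ge1$, and let $x_1,x_2$ be vector-valued $C^1$ functions on $[y_0,y_1]\subset[-L,L]$ with
\[
|x_1'-x_2|\le\epsilon,\qquad |x_2'|\le C_1e^{-\nu|y|}|x_1|+\epsilon,\qquad
|x_1(y_0)|+|x_2(y_0)|\le\epsilon .
\]
Then $|x_1|+|x_2|\le C(C_1,\nu)L^3\epsilon$.
\end{lemma}
\begin{proof}
We integrate twice and use $|y-s|\le\langle y\rangle\langle s\rangle$ to get
\[
|x_1(y)|\le CL^2\epsilon+C_1\langle y\rangle\int_{y_0}^y\langle s\rangle e^{-\nu|s|}|x_1(s)|\,ds .
\]
Gronwall's lemma gives $|x_1|/\langle y\rangle\lesssim L^2\epsilon$, and the bound on $x_2$
follows.
\end{proof}

\subsection{Approximate solutions}
We fix $C_0$ large, so that $|X^0(t)|\le C_0\ell/2$ and $|c^0(t)|\le C_0v/2$ for $|t|\le T$. In
this subsection the parameters satisfy $|t|\le T$, $|X-X^0(t)|\le1$ and $|c|\le C_0v$. We denote
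\begin{gather*}
d_j=X_{j+1}-X_j,\qquad z_j=A^2e^{-\kappa d_j}\lesssim v^2,\qquad z_0=z_N=0,\qquad
\Gamma_j=\lambda(z_{j-1}-z_j),\\
\cT=c\cdot\partial_X+\Gamma\cdot\partial_c,\qquad
\Res(W)=i(\partial_t+\cT)W+W_{xx}+g(W).
\end{gather*}
By \eqref{toda}, we have $\ddot X^0=\Gamma(X^0)$. We use the two weights
\[
\Omega=e^{-\kappa(|x|-C_0\ell)_+/2},\qquad \Omega_\infty=e^{-\nu v|t-|x|/\kappa|}.
\]
For $s\ge0$ and $p=1,2$, they satisfy
\begin{equation}\label{weights}
\int\langle x\rangle^s\Omega^p\,dx\prec1,\qquad
\int\langle x\rangle^s\Omega_\infty^p\,dx\prec v^{-s-1}.
\end{equation}
A function is $\cO(v^k)$ if it is $O_\prec(v^k\Omega)$, together with each of its iterated
derivatives in $\partial_x$, $\partial_X$, $v\partial_c$ and $v^{-1}\partial_t$. It is
$\cO_\infty(v^k)$ if the same holds with $\Omega_\infty$. For quantities independent of $x$ we
omit the weight. The operators $\partial_t$ and $\cT$ gain one factor $v$ in these classes.

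Let $S_0=S(X,0)$, $\Pi_j=\prod_{k\ne j}U(x-X_k)$ and $\sigma_j=\sigma(x-X_j)$. To a profile
$\varphi=\varphi_\infty\sigma U+\tilde\varphi$, with $\varphi_\infty\in\R$ and
$\tilde\varphi\in\cY$, we associate
\[
[\varphi]=\sum_{j=1}^{N-1}z_j\Big\{\varphi_\infty(\sigma_j-\sigma_{j+1})S_0
+\Pi_j\tilde\varphi(x-X_j)-\Pi_{j+1}\tilde\varphi(X_{j+1}-x)\Big\}=\cO(v^2).
\]
The basic interaction estimate is, for $j<k$,
\begin{equation}\label{tails}
e^{-\kappa(x-X_j)_+}\,e^{-\kappa(X_k-x)_+}\lesssim v^{2(k-j)}\Omega .
\end{equation}
It remains true with $\prec$ if we insert polynomial factors, or replace $\kappa$ by
$\sqrt{\kappa^2-c_j^2}$.

\begin{lemma}\label{near}
There are $B\in\R\sigma U+\cY$ and $\alpha\in\R$, depending only on $f$, such that
$W_1=S(X,c)+[B]$ satisfies
\[
\Res(W_1)=\mu_1W_1+\cR_1,\qquad \mu_1=-\sigma_N\sum_k\Gamma_k\delta'(c_k)\prec v^4,
\]
where $\Re\cR_1=\cO(v^4)$, $\Im\cR_1=\cO(v^3)$, and
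\begin{equation}\label{massrate}
2\int S_0\Im\cR_1\,dx=\cT\mathsf n+\cO(v^5),\qquad
\mathsf n(X)=\sum_{j=1}^{N-1}z_j(4\beta d_j+\alpha).
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} (The error of the chain.)
Write $U_k=U_{c_k}(x-X_k)$. The equation of $U_c$ gives
\begin{equation}\label{resS}
\Res(S)=i\Gamma\cdot\partial_cS+\sum_{k\ne l}U_k'U_l'\prod_{n\ne k,l}U_n
+\Big(f(|S|^2)-\sum_kf(|U_k|^2)\Big)S .
\end{equation}
The last two terms are $\cO(v^2)$ by \eqref{tails}. The function
$\partial_cU_c-i\delta'(c)\sigma U_c$ decays exponentially, so the first term is
$\mu_1S+\cO(v^2)$. The bound on $\mu_1$ holds because $\delta'$ is even and $\sum\Gamma_k=0$.

Now let $c=0$. Since $\tilde V$ is even, the first term of \eqref{resS} equals
$-\sum\Gamma_k\Pi_kV(x-X_k)=\lambda[V]$. By \eqref{tails}, the parts of the other terms that
involve the tails of two non-adjacent solitons, or of three solitons, are $\cO(v^4)$. Put
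$y=x-X_j$ and $y'=X_{j+1}-x$. The pair $(j,j+1)$ contributes
$I_j\prod_{k\ne j,j+1}U(x-X_k)$, where
\[
I_j=2U'(y)U'(y')-\big(f(U(y)^2U(y')^2)-f(U(y)^2)-f(U(y')^2)\big)U(y)U(y').
\]
The function $f(\rho\rho')-f(\rho)-f(\rho')$ is a smooth multiple of $(1-\rho)(1-\rho')$. Hence
$I_j/z_j=\Xi(Z(y),Z(y'))$, where $\Xi$ is smooth and $Z$ is the deviation of
$(U,e^{\kappa y}U',e^{\kappa y}(1-U^2))$ from its limit at $+\infty$. We have
$|Z(y)|\lesssim e^{-\kappa y_+}$ and
\[
\Xi(Z,Z')=\Xi(Z,0)+\Xi(0,Z')-\Xi(0,0)+O(|Z||Z'|).
\]
So $I_j/z_j$ is determined, up to $\cO(v^2)$, by its limits as $y'\to\infty$ and as $y\to\infty$.
These limits are $-h_0(y)$ and $-h_0(y')$, where
\[
h_0=-A^{-1}e^{\kappa y}(2\kappa U'+h_1)=A^{-1}L_+(e^{\kappa y}U),\qquad
h_1=\big(\kappa^2+2U^2f'(U^2)\big)U\in\cY .
\]
Here $h_0\in\R\sigma U+\cY$, with $h_0(+\infty)=4f''(1)-4\kappa^2$. The same argument applies to
the $j$-th bracket in $[h_0]$ after we remove the factors with $k\neq j,j+1$, and that bracket has
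the same two limits. Therefore
\begin{equation}\label{res0}
\Res(S)|_{c=0}=[h]+\cO(v^4),\qquad h=h_0+\lambda V .
\end{equation}

\textbf{Step 2.} (Choice of $B$.)
Integration by parts gives
\[
\ip{h_0}{U'}=A^{-1}\lim_{y\to+\infty}\big(e^{\kappa y}UU''-(e^{\kappa y}U)'U'\big)=-2\kappa^2 .
\]
Hence $\ip h{U'}=-2\kappa^2+\lambda M/2=0$. We set
\begin{equation}\label{Binf}
B_\infty=\frac{h(+\infty)}{\kappa^2}
=\frac{4f''(1)}{\kappa^2}-4+\frac{4\delta'(0)}M=2\beta-2 .
\end{equation}
Since $L_+(\sigma U)=\kappa^2\sigma U-\sigma h_1-2\sigma'U'-\sigma''U$, the function
$h-B_\infty L_+(\sigma U)$ belongs to $\cY$. It is orthogonal to $U'$, so by variation of
constants it equals $L_+\tilde B$ for some $\tilde B\in\cY$. Then
$B=B_\infty\sigma U+\tilde B$ solves $L_+B=h$.

Let $L^X=-\partial_x^2-g'(S_0)$. For $\varphi\in\cY$, estimate \eqref{tails} gives
\begin{equation}\label{LX}
\begin{aligned}
L^X\big(\Pi_j\varphi(x-X_j)\big)&=\Pi_j(L_+\varphi)(x-X_j)+\cO(v^2),\\
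L^XS_0&=\kappa^2S_0-\sum_k\Pi_kh_1(x-X_k)+\cO(v^2).
\end{aligned}
\end{equation}
We apply the Leibniz rule to $(\sigma_j-\sigma_{j+1})S_0$ and compare with the formula for
$L_+(\sigma U)$. This yields $L^X[B]=[L_+B]+\cO(v^4)$. With \eqref{res0}, we obtain
$\cR_1|_{c=0}=\cO(v^4)$.

The function $\cR_1$ and all its derivatives in $c$, without the factor $v$, are $\cO(v^2)$. Also
$\cR_1(X,-c)=\overline{\cR_1(X,c)}$. Taylor's formula in $c$ now gives the estimates of
$\Re\cR_1$ and $\Im\cR_1$.

\textbf{Step 3.} (The mass.)
We have
\[
2\Im(\overline{W_1}\cR_1)=\cT|W_1|^2+2\partial_x\Im(\overline{W_1}\partial_xW_1).
\]
Since $\Re W_1-S_0\prec v^2$ and $\Im W_1\prec v$, the left side of \eqref{massrate} is
$\cT\int(|W_1|^2-1)+\cO(v^5)$. By \eqref{tails} and the parity in $c$, the integral
$\int(|W_1|^2-1)$ equals, up to $\cO(v^4)$,
\[
\sum_k\int(|U_{c_k}|^2-1)+\sum_j\int\big(1-U(x-X_j)^2\big)\big(1-U(x-X_{j+1})^2\big)
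+2\int S_0[B].
\]
The first sum is $-Nm+\alpha_1|c|^2+\cO(v^4)$, and
$\cT|c|^2=-(2\lambda/\kappa)\cT\sum z_j$. Since $A^{-1}e^{\kappa y}(1-U^2)\in2\sigma+\cY$, the
second sum is $\sum z_j(4d_j+\alpha_2)+\cO(v^4)$. Since $\int(\sigma_j-\sigma_{j+1})=d_j$, the last
term is $\sum z_j(2B_\infty d_j+\alpha_3)+\cO(v^4)$. The numbers $\alpha_1,\alpha_2,\alpha_3$
depend only on $f$. Finally, $4+2B_\infty=4\beta$ by \eqref{Binf}.
\end{proof}

We now add the sound wave. For all $t\in\R$, let
\begin{equation}\label{nt}
n(t)=\mathsf n(X^0(t))=\frac{8\beta}\kappa v^2\ell\,\Upsilon(vt)+v^2\Upsilon_1(vt).
\end{equation}
Here $\Upsilon_1$ does not depend on $v$, and $\Upsilon,\Upsilon_1$ and their derivatives are
$O(e^{-\nu|\tau|})$. Let $|x|_*$ be a smooth function equal to $|x|$ for $|x|\ge1$. We define
\[
\Theta(t,x)=\frac\kappa4\,n\Big(t-\frac{|x|_*}\kappa\Big),\qquad
\omega=-\frac{\Theta_t}{\kappa^2}.
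\]
Then $\Theta=\cO_\infty(v^2)$, the functions $\Theta_x,\omega$ are $\cO_\infty(v^3)$, and
$\omega_x=\cO_\infty(v^4)$. The function $\omega_t+\Theta_{xx}$ is $\cO(v^3)$ and vanishes for
$|x|\ge1$.

\begin{theorem}\label{approx}
There are a complex function $Z(t,x)=\cO(v^3)$ and a real number $a_0(t)=\cO(v^3)$ with the
following property. Let $\vartheta=a_0\sigma(x-X_N^0)$ and
\begin{equation}\label{W}
W(t,x;X,c)=e^{i(\Theta+\vartheta)}\big((1+\omega)W_1+Z\big).
\end{equation}
If
\begin{equation}\label{tube}
|X-X^0(t)|\le v,\qquad |c-c^0(t)|\le v^2,
\end{equation}
then
\begin{equation}\label{resW}
\Res(W)=\mu W+\cO(v^4)+\cO_\infty(v^5).
\end{equation}
Here $\mu=\mu_1-\vartheta_t$ is real, $\mu\prec v^4$ and $\mu_x=\cO(v^4)$.
\end{theorem}

In \eqref{resW}, and from Section~\ref{energy} on, the symbols $\cO$ and $\cO_\infty$ refer only
to derivatives in $x$.

\begin{proof}
\textbf{Step 1.} (The error at order $v^3$.)
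For $W_2=e^{i\Theta}(1+\omega)W_1$, a direct computation gives
\begin{align*}
e^{-i\Theta}\Res(W_2)={}&(1+\omega)\Res(W_1)+2\big(\omega_x+i(1+\omega)\Theta_x\big)\partial_xW_1\\
&+\big(i\omega_t+i(1+\omega)\Theta_{xx}+2i\Theta_x\omega_x+\omega_{xx}\big)W_1\\
&+\big(\kappa^2\omega-\Theta_x^2+f((1+\omega)^2|W_1|^2)-f(|W_1|^2)\big)(1+\omega)W_1 .
\end{align*}
We have $\omega_{xx}=\cO(v^4)+\cO_\infty(v^5)$ and $\kappa^2+2|W_1|^2f'(|W_1|^2)=\cO(1)$. So
Lemma~\ref{near} and \eqref{tails} imply
\begin{equation}\label{res2}
\Res(W_2)=\mu_1W_2+\omega\sum_j\Pi_jh_1(x-X_j)+ih_2+\cO(v^4)+\cO_\infty(v^5),
\end{equation}
where
\[
h_2=\Im\cR_1+(\omega_t+\Theta_{xx})S_0+2\Theta_x\partial_xS_0=\cO(v^3).
\]
Under \eqref{tube}, replacing $(X,c)$ by $(X^0,c^0)$ changes the two terms of order $v^3$ by
$\cO(v^4)$. In the construction of $Z$ we therefore take $(X,c)=(X^0(t),c^0(t))$.

The function $\Theta$ was chosen to balance the mass. Indeed,
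\[
\int S_0^2\omega_t\,dx=-\frac1{4\kappa}\int\ddot n\Big(t-\frac{|x|}\kappa\Big)dx+\cO(v^4)
=-\frac{\dot n(t)}2+\cO(v^4).
\]
The terms of $S_0h_2$ that contain $\Theta_x$ and $\Theta_{xx}$ add up to
$\partial_x(S_0^2\Theta_x)$, whose integral is zero. Hence \eqref{massrate} gives
\begin{equation}\label{balance}
\int S_0h_2\,dx=\cO(v^4).
\end{equation}

\textbf{Step 2.} (The correction.)
Since $h_1$ is odd, it is orthogonal to $U'$. So $h_1=L_+B_1$ for some $B_1\in\cY$.

Let $b$ be the solution of $b''+f(S_0^2)b=-h_2$ that decays at $-\infty$. The Volterra equation
gives $b,b'\prec v^3\Omega$ for $x\le-C_0\ell$. We cut $[-C_0\ell,C_0\ell]$ at the midpoints
between the solitons and apply Lemma~\ref{ode} $N$ times, with $y=x-X_j$. This gives
$b,b'\prec v^3$ on that interval. The potential decays exponentially to its right, so
\[
b=\big(a_0+a_1(x-X_N)\big)\sigma_NS_0+\tilde b,\qquad a_0,\ a_1,\ \tilde b=\cO(v^3).
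\]
The time derivatives are bounded in the same way, by differentiating the equation of $b$.
Furthermore,
\[
(S_0b'-S_0'b)'=-S_0h_2-b\big(S_0''+g(S_0)\big)=-S_0h_2+\cO(v^5).
\]
Integrating over $\R$ and using \eqref{balance}, we find $a_1=\cO(v^4)$. Hence
$L^X(i\tilde b+i\vartheta S_0)=ih_2+\cO(v^4)$. We define
\[
Z=\omega\sum_j\Pi_jB_1(x-X_j)+i\tilde b .
\]
Since $\partial_tZ=\cO(v^4)$ and $W_2-S_0\prec v$, we have
\[
\Res(W)=e^{i\vartheta}\Res(W_2)-\vartheta_tW-L^X(Z+i\vartheta S_0)+\cO(v^4).
\]
By \eqref{LX}, the term with $L^X$ cancels the two terms of order $v^3$ in \eqref{res2}.
\end{proof}

The next two sections prove that $W$ is accurate throughout the collision. We write
\begin{equation}\label{dec}
\Psi(t,x)=e^{i\gamma(t)}\big(W(t,x;X(t),c(t))+w(t,x)\big),\qquad
\rho=|W|^2,\qquad \eta=|\Psi|^2-\rho .
\end{equation}
With $\zeta_j=U'(x-X_j)$ and $\zeta_0=(UU')(x-X_1)$, we impose
\begin{equation}\label{orth}
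\ip w{\zeta_j}=\ip w{i\zeta_j}=0\quad(1\le j\le N),\qquad \ip w{i\zeta_0}=0 .
\end{equation}
Let $r=\ell/(4\kappa)$, so that $e^{-\kappa r}=v^{1/4}$, and let $J_j=[X_j-r,X_j+r]$. We set
$w_j(y)=w(X_j+y)-i\gamma_jU(y)$, where the real number $\gamma_j$ is fixed by
$\int_{-r}^rUU'\Im w_j=0$. The size of the remainder is
\[
\nw^2=\sum_j\|w_j\|_{0,r}^2+\int_{\R\setminus\bigcup J_j}|w_x|^2+\eta^2 .
\]

\begin{theorem}\label{collision}
A solution satisfying \eqref{data} exists on $[-T,T]$ and has there a decomposition
\eqref{dec}--\eqref{orth} such that
\[
\nw\prec v^3,\qquad |X-X^0|\prec v^2,\qquad |c-c^0|\prec v^3 .
\]
\end{theorem}

\section{Energy estimate method}\label{energy}
In this section we assume that \eqref{dec} and \eqref{orth} hold on a subinterval of $[-T,T]$,
with $C^1$ parameters that satisfy \eqref{tube}, and that
\begin{equation}\label{boot}
\nw\le v^{5/2}.
\end{equation}
Integrating $w_x$ from one window $J_j$ to the next, we bound $|\gamma_j|$ and $|w(x)|$ by a
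constant times $|\gamma_1|+(\ell+|x|)^{1/2}\nw$. The last condition in \eqref{orth} then gives
$|\gamma_1|\lesssim v^{1/4}(|\gamma_1|+\ell^{1/2}\nw)$. Therefore
\begin{equation}\label{point}
|\gamma_1|\lesssim\nw,\qquad |w(x)|\lesssim(\ell+|x|)^{1/2}\nw,\qquad
|\gamma_j|+\|w_x\|_{L^2}+\|\eta\|_{L^2}\prec\nw .
\end{equation}
In particular, $w$ is small for $|x|\le C_0\ell$. Outside this interval, $\Psi_x$ and
$1-|\Psi|^2$ are small in $L^2$. Hence $w$ is bounded and $\eta$ is uniformly small on $\R$.

Let $\chi$ be smooth, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. We define
\begin{gather*}
\xi=\sum_jc_j^0\,\chi\Big(\frac{x-X_j^0}r\Big),\qquad
D=-i\Big(\xi\partial_x+\frac{\xi_x}2\Big),\qquad L=-\partial_x^2-g'(W),\\
Y=i\big(W_{xx}+g(W)\big)+\xi W_x,\qquad \iota_j=(-1)^{N-j}.
\end{gather*}
The terms of $\xi$ have disjoint supports, and $\xi_x=0$ on the windows. Also
$|\partial_x^k\xi|\lesssim v\ell^{-k}$ and $|\xi_t|\lesssim v^2$.

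\begin{lemma}\label{profile}
We have
\begin{align*}
Y&=i\Theta_tW+\cO(v^{3/2})+\cO_\infty(v^4),&
(L-D)\partial_{X_j}W&=\cO(v^{3/2}),\\
(L-D)\partial_{c_j}W&=-i\iota_j\zeta_j+\cO(v)+\cO_\infty(v^3),&
(L-D)(i\mu W)&=\cO(v^4)+\cO_\infty(v^7).
\end{align*}
\end{lemma}
\begin{proof}
By \eqref{tube}, we have $|\xi-c_j|\le v^2$ for $|x-X_j^0|\le2r$. Elsewhere the tail of the $j$-th
soliton is $\cO(v^{1/2})$. Hence $(\xi-c_j)\partial_{X_j}S=\cO(v^{3/2})$. Now
$Y=(\partial_t+\cT)W+i\Res(W)+\xi W_x$, where
\begin{align*}
(\partial_t+\cT)W&=i(\Theta_t-\mu)W+c\cdot\partial_XS+\cO(v^2)+\cO_\infty(v^4),\\
\xi W_x&=-\xi\sum_j\partial_{X_j}S+\cO(v^2).
\end{align*}
With \eqref{resW}, this proves the first estimate.

Next, $\partial_{X_j}W=\partial_{X_j}S+\cO(v^2)$. Differentiating the equation of $U_c$ and using
\eqref{tails}, we get $L\partial_{X_j}S=-ic_j\partial_x\partial_{X_j}S+\cO(v^2)$. This proves the
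second estimate.

For every real function $\phi$,
\begin{equation}\label{gauge}
L(i\phi W)=-i\big(\phi(W_{xx}+g(W))+2\phi_xW_x+\phi_{xx}W\big).
\end{equation}
By the first estimate, $W_{xx}+g(W)=\cO(v)+\cO_\infty(v^3)$. Taking $\phi=\mu$ proves the last
estimate. Finally,
\[
\partial_{c_j}W=i\delta'(c_j)\sigma_jW+i\iota_j\tilde V(x-X_j)+\cO(v).
\]
So \eqref{gauge} gives $L\partial_{c_j}W=i\iota_j(L_-V)(x-X_j)+\cO(v)+\cO_\infty(v^3)$. Since
$L_-V=-U'$ and $D\partial_{c_j}W=\cO(v)$, the third estimate follows.
\end{proof}

We denote $m_X=\dot X-c$, $m_c=\dot c-\Gamma(X)$, and
\begin{gather*}
\cN=g(W+w)-g(W)-g'(W)w=O(|w|^2),\qquad \cA=Lw-\cN,\\
\cR=\Res(W)+im_X\cdot\partial_XW+im_c\cdot\partial_cW .
\end{gather*}
If $\dot W$ is the total time derivative of $W$, then $\cR=i\dot W+W_{xx}+g(W)$. Equation
\eqref{nls} becomes
\begin{equation}\label{eqw}
w_t=-i\cA+i\cR-i\dot\gamma(W+w).
\end{equation}

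\begin{lemma}\label{mod}
We have $m_X\prec\nw+v^4$, $m_c\prec v\nw+v^4$, and $|\dot\gamma|\le C\nw+O_\prec(v^4)$.
\end{lemma}
\begin{proof}
Up to errors $O_\prec(v)$, the function $\partial_{X_k}W$ is real, the functions
$\partial_{c_k}W$ and $iW$ are imaginary, and
\begin{equation}\label{matrix}
\begin{aligned}
\ip{\partial_{X_k}W}{\zeta_j}&=-\iota_j\delta_{jk}\|U'\|_{L^2}^2,&
\ip{\partial_{c_k}W}{i\zeta_j}&=\iota_j\delta_{jk}M/2,\\
\ip{iW}{i\zeta_j}&=0,&\ip{iW}{i\zeta_0}&=2\iota_1/3,
\end{aligned}
\end{equation}
for $1\le j,k\le N$. Here we used $\int UU'=0$. Also $L\zeta_j=\cO(v)$ for $j\ge1$, because
$L_+U'=0$. By the bound on $\gamma_1$ in \eqref{point}, we have $|\ip w{L\zeta_0}|\le C\nw$, with
no logarithmic loss. We differentiate \eqref{orth} and use \eqref{eqw}, \eqref{resW} and
\eqref{boot}. With $\mathsf m=|m_X|+|m_c|+|\dot\gamma|$, we obtain
\begin{gather*}
m_X\prec\nw+v^4+v\mathsf m,\qquad m_c\prec v\nw+v^4+v\mathsf m,\\
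|\dot\gamma|\le C\nw+C|m_c|+O_\prec(v^4+v\mathsf m).
\end{gather*}
Hence $\mathsf m\prec\nw+v^4$, and the lemma follows.
\end{proof}

Our functional is
\[
G=\int|w_x|^2+\Phi(W,w)-\xi\Im(\bar ww_x)\,dx,
\]
where
\[
\Phi(W,w)=F(|W+w|^2)-F(\rho)+2f(\rho)\Re(\overline Ww)
=\big(F(\rho+\eta)-F(\rho)+f(\rho)\eta\big)-f(\rho)|w|^2 .
\]
The last expression shows that $G$ is finite, although $w$ need not decay.

\begin{theorem}\label{G}
Under the assumptions of this section,
\[
C^{-1}\nw^2\le G\le C\nw^2,\qquad
|\dot G|\le Cv\ell^{-1/2}\nw^2+O_\prec(v^4)\nw .
\]
\end{theorem}
\begin{proof}
\textbf{Step 1.} (Coercivity.)
By \eqref{point}, the term with $\xi$ is $O_\prec(v)\nw^2$. Outside the windows,
$F(\rho+\eta)-F(\rho)+f(\rho)\eta$ is comparable to $\eta^2$, and
$f(\rho)\prec v^{1/4}\Omega+v^3\Omega_\infty$. By \eqref{weights} and \eqref{point}, the integral
of $f(\rho)|w|^2$ over this region is $O_\prec(v^{1/4})\nw^2$.

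On $J_j$ we have $W=\iota_jU(x-X_j)+O_\prec(v)$. The contribution of $J_j$ is therefore
$Q_{0,r}(w_j+i\gamma_jU)+O_\prec(v)\nw^2$. Since $L_-U=0$,
\[
Q_{0,r}(w_j+i\gamma_jU)-Q_{0,r}(w_j)
=\big[2\gamma_jU'\Im w_j+\gamma_j^2UU'\big]_{-r}^r\prec v^{1/4}\nw^2 .
\]
By \eqref{orth}, we have $\Lambda_r(w_j)\prec v^{1/4}\nw$. Lemma~\ref{coer} gives the first
assertion.

\textbf{Step 2.} (An identity for $\dot G$.)
The gradients of $\Phi$ in $w$ and in $W$ are $-2(g(W+w)-g(W))$ and $-2\cN$. Hence
\[
\dot G=2\ip{\cA-Dw}{w_t}-2\ip\cN{\dot W}-\int\xi_t\Im(\bar ww_x),
\]
where the first two integrands are added before integration. Integration by parts gives
\begin{align*}
2\ip{\cA-Dw}{-i\cA}&=-2\int\xi_x|w_x|^2+\frac12\int\xi_{xxx}|w|^2
+\int\xi_x\Phi_3-2\ip\cN{\xi W_x},\\
\ip{\cA-Dw}{i(W+w)}&=-\ip w{Y+\tfrac12\xi_xW},
\end{align*}
with $\Phi_3=\Phi-\frac12\partial_w\Phi[w]=O(|w|^3)$. We insert \eqref{eqw} and use
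$\dot W+i\cR+\xi W_x=Y$. The result is
\begin{equation}\label{dG}
\begin{aligned}
\dot G={}&\int\Big(-2\xi_x|w_x|^2+\frac12\xi_{xxx}|w|^2+\xi_x\Phi_3-\xi_t\Im(\bar ww_x)\Big)\\
&-2\ip\cN Y+\dot\gamma\ip w{2Y+\xi_xW}+2\ip{(L-D)w}{i\cR}.
\end{aligned}
\end{equation}
All the integrals in \eqref{dG} converge. In the last one, the parts of $Lw$ and of $\cR$ that do
not decay are real multiples of $W$, and $\Re(W\,\overline{iW})=0$.

\textbf{Step 3.} (Estimate of $\dot G$.)
The function $\xi_x$ is supported outside the windows, on a set of length $O(\ell)$. By
\eqref{point}, the first line of \eqref{dG} is $O(v/\ell)\nw^2$.

For the second line we use \eqref{weights}, \eqref{point} and Lemmas~\ref{profile} and~\ref{mod}.
We have the pointwise identity
\[
\Re(\cN\,\overline{iW})=\big(f(\rho+\eta)-f(\rho)\big)\Re(w\,\overline{iW}).
\]
Therefore
\[
\ip\cN Y\prec\int v^3\Omega_\infty|\eta||w|+\int(v^{3/2}\Omega+v^4\Omega_\infty)|w|^2
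\prec v^{3/2}\nw^2 .
\]
Next, $\ip wY\prec v^{3/2}\nw$. Since $2\Re(\overline Ww)=\eta-|w|^2$ and
$\|\xi_x\|_{L^2}\lesssim v\ell^{-1/2}$, we also have $|\ip w{\xi_xW}|\lesssim v\ell^{-1/2}\nw$. So
the term with $\dot\gamma$ satisfies the required bound.

It remains to consider $i\cR=i\Res(W)-m_X\cdot\partial_XW-m_c\cdot\partial_cW$. We move $L-D$ to
the second factor and use $\ip w{i\zeta_j}=0$. The modulation terms and the term $i\mu W$ then
contribute
\[
O_\prec\big(v^{3/2}|m_X|+v|m_c|+v^4\big)\nw\prec v^{3/2}\nw^2+v^4\nw .
\]
The part $\cO(v^4)$ of \eqref{resW} contributes $O_\prec(v^4)\nw$. For a function
$Z_\infty=\cO_\infty(v^5)$, we integrate by parts only once:
\[
|\ip{Lw}{Z_\infty}|\lesssim\int|w_x||\partial_xZ_\infty|
+\big(|f(\rho)||w|+|\eta|+|w|^2\big)|Z_\infty|\prec v^{9/2}\nw+v^3\nw^2 .
\]
The term $\ip{Dw}{Z_\infty}$ is $O_\prec(v^6)\nw$. This completes the proof.
\end{proof}

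\section{Proof of Theorem \ref{collision}}\label{coll}
\textbf{Step 1.} (The initial decomposition.)
At $t=-T$, the quantities $X^0-X^-$, $c^0-c^-$, $[B]$ and $\Theta$ are $O(v^{20})$. By
\eqref{data}, \eqref{W} and (D2), the function $\Psi(-T)$ is within $O_\prec(v^3)$ of a constant
rotation of $W(-T;X^0,c^0)$ in $H^1(|x|\le2C_0\ell)$. By (D1), both functions have energy
$O_\prec(v^6)$ outside this interval.

By \eqref{matrix}, the Jacobian of the conditions \eqref{orth} in $(X,c,\gamma)$ is uniformly
invertible. The implicit function theorem gives a decomposition with
\[
\nw+|X-X^0|+|c-c^0|\prec v^3\qquad\text{at }t=-T .
\]
The solution and its $C^1$ decomposition persist as long as \eqref{tube} and \eqref{boot} hold.
Let $[-T,T_*]\subset[-T,T]$ be the maximal interval on which they do.

\textbf{Step 2.} (Estimate of the remainder.)
We apply Gronwall's lemma to $\sqrt G$, using Theorem~\ref{G}. The amplification factor is at
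most $\exp(Cv\ell^{-1/2}T)=\exp(CK\sqrt\ell)\prec1$. Hence $\nw\prec v^3+Tv^4\prec v^3$ on
$[-T,T_*]$. Lemma~\ref{mod} then gives $m_X\prec v^3$ and $m_c\prec v^4$.

\textbf{Step 3.} (Estimate of the parameters.)
In the variable $\tau=vt\in[-K\ell,K\ell]$, the functions $x_1=X-X^0$ and $x_2=(c-c^0)/v$ satisfy
\[
x_1'-x_2\prec v^2,\qquad |x_2'|\le Ce^{-\nu|\tau|}|x_1|+O_\prec(v^2).
\]
Lemma~\ref{ode} gives $|x_1|+|x_2|\prec v^2$. Thus \eqref{tube} and \eqref{boot} are strict
inequalities on $[-T,T_*]$, and $T_*=T$. \qed

\section{Stability after the collision}\label{after}

\subsection{Modulation and localized momentum}
When the solitons are far apart, we modulate each of them separately. We now denote
\[
u_j(y)=e^{-i\gamma_j}\Psi(t,X_j+y)-U_{c_j}(y),
\]
where the new parameters $(X_j,c_j,\gamma_j)$ are fixed by
\begin{equation}\label{orth2}
\ip{u_j}{U'}=\ip{u_j}{iU_{c_j}'}=\ip{u_j}{iUU'}=0 .
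\end{equation}
At the black soliton the Jacobian is triangular, with diagonal $\|U'\|_{L^2}^2$, $-M/2$, $-2/3$.
So these parameters are well defined when $\Psi$ is bounded and close to a slow soliton on a
long interval.

Let $R$ be large. We suppose that the windows $J_j=[X_j-R,X_j+R]$ are at mutual distance at least
$1$, and we denote the complement of their union by $J^c$. We set
\[
\cD^2=\sum_j\|u_j\|^2_{c_j,R}+\int_{J^c}|\Psi_x|^2+(1-|\Psi|^2)^2,
\]
and we assume that $R^3\cD\le1$ and that the $c_j$ are small.

In this section $\rho=|\Psi|^2$. On $J^c$ we have $|\rho-1|\lesssim\cD$, so we can write
$\Psi=\sqrt\rho\,e^{i\theta}$ there. The momentum density on $J^c$ and the momentum of a window are
\[
p=(\rho-1)\theta_x,\qquad p_j=\int_{J_j}\Im(\overline\Psi\Psi_x)\,dx-\delta_j .
\]
Here $\delta_j$ is the small number congruent to $\theta(X_j+R)-\theta(X_j-R)-\pi$ modulo $2\pi$.

\begin{lemma}\label{static}
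Under these assumptions, with $\|u_j\|=\|u_j\|_{c_j,R}$,
\begin{gather}
C^{-1}\|u_j\|^2-Ce^{-\kappa R/2}\le\int_{J_j}e(\Psi)-\sE(c_j)
\le C\|u_j\|^2+Ce^{-\kappa R/2},\label{sE}\\
|p_j-\sP(c_j)|\lesssim\|u_j\|^2+e^{-\kappa R/2},\label{sP}\\
|\dot X_j-c_j|\lesssim\|u_j\|+e^{-\kappa R/2}.\label{sX}
\end{gather}
\end{lemma}
\begin{proof}
We drop the index $j$. Since $u$ is bounded, the integrals in \eqref{orth2}, restricted to
$[-R,R]$, are $O(e^{-\kappa R/2})$. The first variation of the energy of the window is
$-2c\Re\int_{-R}^RiU_c'\bar u$ plus a boundary term that contains $U_c'(\pm R)$. It is therefore
$O(e^{-\kappa R/2})$. The quadratic term is $Q_{c,R}(u)$, and the remainder is at most
$CR^{5/2}\|u\|^3\le CR^{-1/2}\|u\|^2$. Since $|\Lambda_R(u)|\lesssim|c|\|u\|+e^{-\kappa R/2}$,
Lemma~\ref{coer} gives \eqref{sE}.

The first variation of $p_j$ is
\[
-2\Re\int_{-R}^RiU_c'\bar u+\big[(1-|U_c|^{-2})\Im(\overline{U_c}u)\big]_{-R}^R
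=O(e^{-\kappa R/2}).
\]
To bound the remainder, we write $p_j$ as the momentum of the window of radius $1$ plus
$\int_{1\le|y|\le R}p$. The first part is a smooth function on $H^1(-1,1)$ near $U_c$. For the
second part, let $\rho_c,\theta_c$ be the density and phase of $U_c$, and put
\[
\tilde\eta=2\Re(\overline{U_c}u)+|u|^2,\qquad \phi=\Im\ln(1+u/U_c).
\]
The variation of $p$ is $\tilde\eta\phi'+(\rho_c-1)\phi'+\theta_c'\tilde\eta$, and
$\|\tilde\eta\|_{L^2}+\|\phi'\|_{L^2}\lesssim\|u\|$ on this region. In the last two terms, the
nonlinear parts of $\phi'$ and $\tilde\eta$ are $O(|u|^2+|u||u'|)$ and the coefficients decay
exponentially. So the remainder is $O(\|u\|^2)$, which proves \eqref{sP}.

Finally,
\[
u_t=(\dot X-c)U_c'-\dot c\,\partial_cU_c-i\dot\gamma(U_c+u)+\dot Xu'
+i\big(u''+g(U_c+u)-g(U_c)\big).
\]
We differentiate \eqref{orth2}, move the derivatives onto the test functions, and invert the
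Jacobian. This gives \eqref{sX}.
\end{proof}

Let $\phi(t,x)$ be a smooth bounded cutoff. We assume that it is equal to a constant
$\phi|_{J_k}$ near each window, and that its derivatives have compact support in $x$. We define
\[
P[\phi]=\int_{J^c}\phi\,p\,dx+\sum_k\phi|_{J_k}\,p_k .
\]
This quantity does not change when the endpoints of the windows are moved. The following identity
is the form of the monotonicity formula of \cite{BGS} that we need.

\begin{lemma}\label{flux}
We have
\[
\frac d{dt}P[\phi]=\int\phi_tp+\phi_x\mathcal J+\frac12\phi_{xxx}(\ln\rho-\rho+1)\,dx,
\]
where
\[
\mathcal J=(2+\rho^{-1})(\partial_x\sqrt\rho)^2+(2\rho-1)\theta_x^2+(1-\rho)f(\rho)-F(\rho).
\]
In particular, $\cP=P[1]$ is conserved. On $J^c$, the functions $\mathcal J$ and
$\ln\rho-\rho+1$ are $O(e(\Psi))$, and
\begin{equation}\label{sonic}
\min\big(\mathcal J,e(\Psi)\big)\ge(1-C\cD)\kappa|p| .
\end{equation}
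\end{lemma}
\begin{proof}
Put $\jmath=\Im(\overline\Psi\Psi_x)$. Equation \eqref{nls} gives
\[
\jmath_t+\partial_x\big(2|\Psi_x|^2-\tfrac12\rho_{xx}-\rho f(\rho)-F(\rho)\big)=0
\quad\text{on }\R,\qquad
\theta_t=-\theta_x^2+f(\rho)+\frac{\partial_x^2\sqrt\rho}{\sqrt\rho}\quad\text{on }J^c .
\]
We shift $\theta$ by a multiple of $\pi$ on each component of $J^c$ and extend it smoothly across
each window $J_k$, with increment $\delta_k$. Then $P[\phi]=\int\phi(\jmath-\theta_x)$. On $J^c$,
the flux of $\jmath-\theta_x$ is $\mathcal J+\frac12\partial_x^2(\ln\rho-\rho+1)$, which proves the
identity. Both $\mathcal J$ and $e(\Psi)$ are at least
$(1-C\cD)(\theta_x^2+\kappa^2(\rho-1)^2/4)$, which proves \eqref{sonic}.
\end{proof}

\subsection{The energy carried by sound}
By \eqref{nt} and \eqref{beta},
\begin{equation}\label{Es}
\cE:=\frac\kappa4\int_\R\dot n(t)^2\,dt=\cE_v+O(v^5\ell).
\end{equation}
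We take $R=\nu vT=\nu K\ell$, so that $e^{-\kappa R/2}\le v^{20}$.

\begin{theorem}\label{post}
A solution satisfying \eqref{data} exists for all $t\ge T$. Its parameters, defined by
\eqref{orth2}, satisfy $X(T)-X^0(T)\prec v^2$ and $c(T)-c^+\prec v^3$. For all $t\ge T$,
\begin{gather*}
|c(t)-c(T)|\lesssim v^4,\qquad
\sum_j\|u_j\|^2+\int_{J^c\cap\{|x|\le\kappa t/4\}}e(\Psi)\lesssim v^5,\\
\int_{|x|\ge\kappa t/4}e(\Psi)=\cE+O(v^5).
\end{gather*}
\end{theorem}
\begin{proof}
For $1\le j\le N-1$, we define
\[
\phi_0=\sigma\Big(\frac{4x}{\kappa t}+2\Big),\qquad
\phi_j=\sigma\Big(\frac{x-\frac12(c_j^++c_{j+1}^+)t}{\nu vt}\Big),\qquad
\phi_N=\sigma\Big(\frac{4x}{\kappa t}-2\Big).
\]
Let $P_j=P[\phi_j]$. We decompose the energy as
\begin{equation}\label{split}
E(\Psi)=\sum_j\sE(c_j)+E_{\rm in}+E_{\rm out},\qquad
E_{\rm out}=\int(1-\phi_0+\phi_N)e(\Psi).
\end{equation}
By \eqref{sE}, up to errors $O(v^{20})$, the term $E_{\rm in}$ is comparable to
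\begin{equation}\label{Ein}
\sum_j\|u_j\|^2+\int_{J^c}(\phi_0-\phi_N)e(\Psi).
\end{equation}
The outgoing momentum is $P_{\rm out}=P_N+P_0-\cP=\int(\phi_N-(1-\phi_0))p$.

\textbf{Step 1.} (The state at time $T$.)
We use Theorem~\ref{collision} and \eqref{W}. At time $T$, the function $[B]$ is $O(v^{20})$, and
so are $\Theta$ and $\omega$ for $|x|\le3\kappa T/4$. The solitons are at distance at least $7R$
from each other. Hence, on each window, $\Psi(T)$ is within $O_\prec(v^3)$ of a rotated soliton in
$H^1$. The new parameters therefore differ from those of Theorem~\ref{collision} by
$O_\prec(v^3)$, and $E_{\rm in}(T)\prec v^6$.

On each half-line $\pm x\ge\kappa T/4$, the function $W$ is a constant rotation of
$e^{i\Theta}(1+\omega)$, up to an exponentially small error. There
$\Theta_x=\mp\Theta_t/\kappa$. So $e(W)$ and $\pm\kappa p(W)$ are both equal to
\[
\frac{2\Theta_t^2}{\kappa^2}+\cO_\infty(v^8)
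=\frac18\,\dot n\Big(T-\frac{|x|}\kappa\Big)^2+\cO_\infty(v^8).
\]
On these half-lines, $W_x$ and $1-|W|^2$ are $O_\prec(v^{5/2})$ in $L^2$. By \eqref{point}, the
functions $w_x$, $\eta$ and $wW_x$ are $O_\prec(v^3)$ in $L^2$. Consequently,
\begin{equation}\label{atT}
E_{\rm out}(T)=\cE+O_\prec(v^{11/2}),\qquad \kappa P_{\rm out}(T)=\cE+O_\prec(v^{11/2}).
\end{equation}

\textbf{Step 2.} (Monotonicity.)
Let $C_*$ be a large constant. We work on the maximal interval starting at $T$ on which
\begin{equation}\label{boot2}
\cD^2\le C_*v^5\ell^2,\qquad |c_j-c_j^+|\le v^2,\qquad |X_j-c_j^+t|\le\nu vt .
\end{equation}
These inequalities are strict at time $T$, because $|X_j(T)-c_j^+T|\le(2N/\kappa+1)\ell$ and $K$
is large. In the rest of the proof the implicit constants do not depend on $C_*$, provided that
$v$ is small in terms of $C_*$. We write $\Delta$ for the increment between $T$ and $t$.

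The derivatives of the $\phi_j$ are supported in $J^c\cap\{|x|\le3\kappa t/4\}$. Also
$\partial_x\phi_j\ge0$ and $\partial_t\phi_j=-(x/t)\partial_x\phi_j$. By Lemma~\ref{flux},
\[
\dot P_j\ge-C\|\partial_x^3\phi_j\|_{L^\infty}\cD^2\ge-CC_*\frac{v^5\ell^2}{(vt)^3}.
\]
For $j=0$ and $j=N$, the denominator $(vt)^3$ can be replaced by $t^3$. Integrating from $T$, we get
\begin{equation}\label{mono}
\Delta P_j\ge-CC_*v^4\quad(1\le j\le N-1),\qquad \Delta P_{\rm out}\ge-CC_*v^7 .
\end{equation}
By \eqref{sonic}, we have $E_{\rm out}\ge(1-C\cD)\kappa P_{\rm out}$. With \eqref{atT} and
\eqref{mono}, this gives
\begin{equation}\label{low1}
\Delta E_{\rm out}\ge-v^5 .
\end{equation}

\textbf{Step 3.} (The energy of the solitons.)
By \eqref{sP},
\begin{equation}\label{Pc}
\sP(c_j)=P_{j-1}-P_j+O(\cD^2+e^{-\kappa R/2}).
\end{equation}
Also $P_N$ and $\cP-P_0$ are $O(\cD^2)$. Since $\sE'=c\,\sP'$, Cauchy's mean value theorem gives
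$\Delta\sE(c_j)=\bar c_j\Delta\sP(c_j)$ with $|\bar c_j-c_j^+|\le v^2$. Summing by parts and using
\eqref{mono}, we obtain
\begin{equation}\label{low2}
\begin{aligned}
\sum_j\Delta\sE(c_j)&=\sum_{j=1}^{N-1}(\bar c_{j+1}-\bar c_j)\Delta P_j+O(C_*v^6\ell^2)\\
&\ge\nu v\sum_{j=1}^{N-1}|\Delta P_j|-CC_*v^5 .
\end{aligned}
\end{equation}

\textbf{Step 4.} (Conclusion.)
By conservation of energy, the increments of the three terms of \eqref{split} add up to zero. By
\eqref{Ein}, \eqref{low1}, \eqref{low2} and Step~1, each of them is at least $-CC_*v^5$. So each
of them is $O(C_*v^5)$. It follows that
\[
|E_{\rm in}|+|E_{\rm out}-\cE|+v\sum_{j=1}^{N-1}|\Delta P_j|\lesssim C_*v^5 .
\]
Hence $\cD^2\le C\cE+CC_*v^5\le\frac12C_*v^5\ell^2$, if $C_*$ is large and $v$ is small. By
\eqref{Pc}, we have $|\Delta c_j|\lesssim C_*v^4$. By \eqref{sX}, we have
$|\dot X_j-c_j^+|\lesssim C_*^{1/2}v^{5/2}$. All the inequalities in \eqref{boot2} remain strict,
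so they hold for every $t\ge T$. The remaining assertions follow from \eqref{Ein}.
\end{proof}

\section{Proof of the main results}\label{final}

\begin{proof}[Proof of Theorem \ref{stable}]
For $|t|\le T$ we take the parameters of Theorem~\ref{collision}. By \eqref{W} and \eqref{point},
the function $e^{-i\gamma}\Psi-S(X,c)$ is $O_\prec(v^2)$ in $H^1(|x|\le2C_0\ell)$. The energies of
$\Psi$ and $S$ in $|x|\ge C_0\ell$ are $O_\prec(v^5)$. So (ii) follows from (D3).

For $t\ge T$ we take the parameters of Theorem~\ref{post}. Since
$\|u_j\|_{H^1(-R,R)}\lesssim R\|u_j\|$, property (D3) gives
\begin{equation}\label{distD}
\dist\big(\Psi,S(X,c)\big)\lesssim R\cD+e^{-\kappa R/2}.
\end{equation}
This is $O_\prec(v^{5/2})$. Also $c-c^0\prec v^3$, and $|\dot X-c|\lesssim v^{5/2}$ by \eqref{sX}.
This proves (ii).

The first estimate in (iii) follows from Theorem~\ref{post} and \eqref{Es}. The second follows
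from \eqref{sE}, because the energy in $10\ell/\kappa\le|x-X_j|\le R$ is $O(\|u_j\|^2+v^{10})$.
\end{proof}

The next result is proved in Appendix~\ref{appB}.

\begin{theorem}\label{incoming}
For small $v$, there is a solution $\Psi$ of \eqref{nls} on $(-\infty,-T]$ such that
\[
\dist\big(\Psi(t),S(X^-(t),c^-)\big)\le e^{-\kappa\nu v|t|/16}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The solution of Theorem~\ref{incoming} satisfies (i) and \eqref{data}. For $t<-T$ it satisfies
(ii) with $(X,c)=(X^-,c^-)$. Theorem~\ref{stable} gives (ii) for $t\ge-T$, and (iii). Letting
$t\to-\infty$ and using (D1), we find $E(\Psi)=\sum_j\sE(c_j^-)$. Then (iv) follows from
\eqref{split}, Theorem~\ref{post} and \eqref{Es}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{two}]
Up to translations in space and time, the solution of \eqref{toda} with $s^-=(1,-1)$ is
\[
q_2=-q_1=\frac1\kappa\ln\cosh(\kappa\tau)+\frac1{2\kappa}\ln\frac{4\kappa A^2}M .
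\]
Thus $\Upsilon=\frac M{4\kappa}\sech^2(\kappa\tau)$ and $\int\Upsilon'^2=M^2/(15\kappa)$. This gives
the value of $\cE_v$.

The momentum $\cP$ is defined for all times, with the windows of Section~\ref{energy} when
$|t|\le T$, and the proof of Lemma~\ref{flux} shows that it is conserved. Letting $t\to-\infty$
gives $\cP=\sP(v)+\sP(-v)=0$. By \eqref{sP}, we have $\sP(c_1)+\sP(c_2)=O(v^5\ell^2)$ for
$t\ge T$. Hence $c_1+c_2=O(v^5\ell^2)$. Since $\sE$ is even, (iv) becomes
\[
\sE(c_2)-\sE(v)=-\tfrac12\cE_v+O(v^5\ell).
\]
By (ii), we have $\sE'=-Mv(1+O(v))$ between $v$ and $c_2$. Therefore
$c_2-v=\cE_v/(2Mv)+O(v^4\ell)$.
\end{proof}

\appendix
\section{Auxiliary results on a single soliton}\label{appA}

\begin{proof}[Proof of Lemma \ref{tw}]
Let $\rho_c$ be the even nonconstant solution of
\[
\rho'^2=4\rho F(\rho)-c^2(1-\rho)^2
\]
whose minimum is the simple zero $c^2/(4F(0))+O(c^4)$ of the right side. It is smooth in
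$(y,c^2)$, and $\rho_0=U^2$. Put $\kappa_c=\sqrt{\kappa^2-c^2}$. For $y\ge1$, a quadrature shows
that $\kappa_cy+\ln(1-\rho_c)$ is a smooth function of $(\rho_c,c^2)$ up to $\rho_c=1$. Hence
$1-\rho_c$ is a smooth function of $(e^{-\kappa_c|y|},c^2)$ for $|y|\ge1$.

For $c\ne0$, the function
\[
U_c=-\sqrt{\rho_c}\,\exp\Big(ic\int_{-\infty}^y\frac{\rho_c-1}{2\rho_c}\Big)
\]
solves the profile equation. For $y\le-1$ this formula is smooth in $c$ through $c=0$. By smooth
dependence for the profile equation, $U_c$ is smooth in $c$ for all $y$. The decay estimates follow
from the polar representation on $|y|\ge1$, and the symmetry in $c$ is clear.

Integration by parts gives $\sP'=2\ip{-iU_c'}{\partial_cU_c}$ and $\sE'=c\,\sP'$. In particular,
$M=2\ip V{U'}$. Differentiating the profile equation at $c=0$ gives $L_-V=-U'$. The identity
$\Im(\overline{U_c}U_c')=c(\rho_c-1)/2$ gives $-M=-m/2-\delta'(0)$, and also
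\begin{equation}\label{wr}
UV'-U'V=\tfrac12(U^2-1).
\end{equation}
Thus $V(0)=1/(2U'(0))$. The function $V(-y)$ also solves \eqref{wr}. Comparing the limits at
$+\infty$, we get $V(y)-V(-y)=\delta'(0)U(y)$. This says that $V-\delta'(0)\sigma U$ is even.
\end{proof}

\begin{proof}[Proof of Lemma \ref{coer}]
Let $b$ be real, with $b'\in L^2$ and $\ip b{U'}=0$, and put $Q_-(b)=\int b'^2-f(U^2)b^2$. We write
$b=sV+b_0$ with $s\in\R$ and $b_0(0)=0$. Since $L_-V=-U'$, the functions $b$ and $V$ are
$Q_-$-orthogonal, and $Q_-(V)=-M/2$. Since $L_-U=0$ and $b_0(y)^2=o(|y|)$ at the origin, we can
integrate by parts on each half-line. This gives
\[
Q_-(b)=Q_-(b_0)+\frac M2s^2=\int U^2\big((b_0/U)'\big)^2+\frac M2s^2\ge0 .
\]
If $Q_-(b)=0$, then $b$ is a multiple of $U$ on each half-line. The condition $\ip b{U'}=0$ forces
the two multiples to agree. If moreover $\ip b{UU'}=0$, then $b=0$.

Suppose that the lemma is false. Then there are $c_n\to0$, $R_n\to\infty$ and $u_n$ such that
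$\|u_n\|_{c_n,R_n}=1$, $\Lambda_{R_n}(u_n)\to0$ and $\limsup Q_{c_n,R_n}(u_n)\le0$. A subsequence
converges to some $u$, locally uniformly and weakly in $H^1_{loc}$. We have $u'\in L^2$,
$\Re u\in L^2$ and $\Lambda_\infty(u)=0$.

The form $Q_{c,R}(u)$ is the sum of $\int|u'|^2+\kappa^2(\Re\overline{U_c}u)^2$ and of terms without
derivatives whose coefficients decay exponentially. The latter terms converge along the
subsequence. Hence $\ip{L_+\Re u}{\Re u}+Q_-(\Im u)\le0$, which implies $u=0$. Then these terms and
$u_n(0)$ tend to zero, so $\liminf Q_{c_n,R_n}(u_n)\ge\min(1,\kappa^2)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{examples}]
Let $H(u)=(1-u^2)/\sqrt{F(u^2)}$, so that $m=2\int_0^1H$. By \eqref{wr}, the even function
$V_e=V-\delta'(0)U/2$ satisfies $(V_e/U)'=(U^2-1)/(2U^2)$ and $V_e(0)=H(0)/2$. We integrate by
parts in $M=2\int_0^\infty(U^2-1)'V_e/U$ and obtain
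\[
M=\lim_{\epsilon\to0}\Big(\frac{H(0)}\epsilon-\int_\epsilon^1\frac{(1-u^2)H(u)}{u^2}\,du\Big).
\]
Equivalent formulas appear in \cite{Ch,LQ}.

If $f$ has degree at most two and satisfies \eqref{H1}, then $F=k^{-2}(1-\rho)^2(1+a\rho)$ with
$k>0$ and $a>-1$. Put $I=\int_0^1(1+au^2)^{-1/2}du$. Then $m=2kI$,
$M=k(\sqrt{1+a}+I)>0$, and
\[
\beta=\frac{\sqrt{1+a}-I}{\sqrt{1+a}+I}-\frac{3a}{1+a}.
\]
For $a=0$ this is zero. For $a>0$ we have $I>(1+a)^{-1/2}$, so
$\beta<\frac a{2+a}-\frac{3a}{1+a}<0$. For $-1<a<0$ all these inequalities are reversed, so
$\beta>0$.

If $f=1-\rho^k$ with $k\ge2$, then
$F(\rho)/(1-\rho)^2=-\int_0^1(1-s)f'(1-s(1-\rho))\,ds$ is increasing in $\rho$. Hence $H\le H(0)$
and $M\ge2H(0)>0$. Finally, $\beta=2-k-m/M<0$.
\end{proof}

\section{Proof of Theorem \ref{incoming}}\label{appB}
Let $T_n\to\infty$, and let $\Psi_n$ be the solution with $\Psi_n(-T_n)=S(X^-(-T_n),c^-)$. We use
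the decomposition of Section~\ref{after} with the variable radius $R(t)=\nu v|t|$, and we put
$\epsilon(t)=e^{-\kappa R(t)/8}$. For $t\le-T$ we have $\epsilon\le v^{20}$. At time $-T_n$, the
quantities $\cD$, $|X-X^-|$ and $|c-c^-|$ are $O(\epsilon^4)$. We consider the maximal subinterval
of $[-T_n,-T]$ starting at $-T_n$ on which
\begin{equation}\label{boot3}
\cD\le\epsilon,\qquad |X-X^-|\le1,\qquad |c-c^-|\le v^2 .
\end{equation}

We take $\phi_0=1$, $\phi_N=0$ and
\[
\phi_j=\sigma\Big(\frac{x-\frac12(c_j^-+c_{j+1}^-)t}{\nu v|t|}\Big),\qquad 1\le j\le N-1 .
\]
Since $v|t|\ge\ell$, Lemma~\ref{flux} gives $|\dot P_j|\lesssim\epsilon^2/\ell$. We integrate this
and use \eqref{Pc} to get
\[
|c(t)-c^-|\lesssim\frac{\epsilon(t)^2}{v\ell},\qquad
|\sE(c_j(t))-\sE(c_j^-)|\lesssim\frac{\epsilon(t)^2}\ell .
\]
Conservation of energy and \eqref{sE} now give $\cD^2\lesssim\epsilon^2/\ell+\epsilon^4$. By
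\eqref{sX}, we have $|X-X^-|\lesssim\epsilon/v$. So the inequalities \eqref{boot3} remain strict,
and they hold on $[-T_n,-T]$. By \eqref{distD},
\[
\dist\big(\Psi_n(t),S(X^-(t),c^-)\big)\le C(R+v^{-1})\epsilon\le\epsilon^{1/2}.
\]

The functions $\Psi_n$ are uniformly bounded. The functions $\partial_x\Psi_n$ and $1-|\Psi_n|^2$
are bounded in $L^2$, and $\partial_t\Psi_n$ is bounded in $H^{-1}$. Hence a subsequence converges
locally uniformly on $(-\infty,-T]\times\R$, and weakly in $H^1_{loc}$ at each time. The limit
$\Psi$ is a distributional solution with the same bounds, and the estimate of $\dist$ passes to the
limit by lower semicontinuity.

The difference between $\Psi$ and the strong solution with data $\Psi(t_0)$ is locally bounded in
time with values in $H^1$, and it vanishes at $t_0$. An $L^2$ estimate and Gronwall's lemma show
that it is zero. So $\Psi$ is a strong solution. \qed

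\end{document}
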